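\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\g}{\varphi}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\Hn}{\mathbb{H}^{n+1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[The horospherical $p$-Minkowski problem without symmetry]{The horospherical $p$-Minkowski problem without symmetry and a logarithmic Brunn-Minkowski inequality in hyperbolic space}
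\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li and Xu introduced the horospherical $p$-Minkowski problem in $\Hn$ and solved it, up to a multiplicative constant, for smooth positive even data. We remove the evenness assumption for every $p\neq -n$; at $p=-n$ this is known to be impossible. For $p<n$ we also remove the constant.

For $p\geq 0$ we solve the problem for arbitrary Borel measures. We give necessary and sufficient conditions for existence, and prove that the solution of each prescribed volume is unique, apart from the translations of a lens when $p=0$. In particular, a horospherically convex body other than a lens is determined by its horospherical surface area measure. Uniqueness fails for $-n\leq p<0$. The main tool is a sharp Brunn-Minkowski inequality: the volume radius is concave under linear interpolation of horospherical support functions.
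\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{An overview of the Minkowski problem in Euclidean space}
Minkowski's theorem describes which Borel measures on $\Sn$ are surface area measures of convex bodies in $\R^{n+1}$, and says that the measure determines the body up to translation. Existence comes from a constrained minimization, and uniqueness from the Brunn-Minkowski inequality; see \cite{Sch14}. Lutwak \cite{Lut93} posed the $L_p$ version of the problem and solved it for even data. Data without symmetry were treated later, for example by Chou and Wang \cite{CW06}. This paper proves the corresponding existence and uniqueness theorems in hyperbolic space.

\subsection{The horospherical $p$-Minkowski problem}
Let $n\geq1$. We use the hyperboloid $\Hn\subset\R^{n+1,1}$ with origin $O=(0,1)$, and write $\omega_n=|\Sn|$. For $z\in\Sn$, the sublevel sets of the Busemann function $b_z(X)=\log(-\langle X,(z,1)\rangle)$ are the horo-balls centered at $z$. An \emph{h-convex body} is a compact intersection of closed horo-balls with non-empty interior. It is a \emph{polytope} if finitely many horo-balls suffice, and a \emph{lens} if two suffice. Its horospherical support function is
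\[
u_K(z)=\max_{X\in K}b_z(X),\qquad \g_K=e^{u_K}.
\]
Almost every $X\in\partial K$ lies on exactly one supporting horosphere, whose center we call $G(X)$. The \emph{horospherical surface area measure} $S(K,\cdot)$ is the image under $G$ of the area measure of $\partial K$, and $dS_p(K,\cdot)=\g_K^{-p}dS(K,\cdot)$.

Given a Borel measure $\mu$ on $\Sn$, the horospherical $p$-Minkowski problem \cite{LX22,LWX23} asks for an h-convex body $K$ and a constant $\gamma>0$ such that
\begin{equation}\label{eq-measure}
S_p(K,\cdot)=\gamma\mu .
\end{equation}
For $d\mu=f\,d\sigma$ and smooth uniformly h-convex $K$, this reads
\begin{equation}\label{eq-smooth}
\g^{-p}\det A[\g]=\gamma f,\qquad
A[\g]:=D^2\g-\frac{|D\g|^2}{2\g}I+\frac12\Big(\g-\frac1\g\Big)I>0 .
\end{equation}
Li and Xu proved the following theorem with a volume preserving flow.

\begin{thmA}[{\cite[Theorem 7.2]{LX22}}]
If $p\in\R$ and $f$ is smooth, positive and even, then \eqref{eq-smooth} has a smooth even solution for some $\gamma>0$.
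\end{thmA}

Chen \cite{Che23} showed that one can take $\gamma=1$ when $-n\leq p<n$. Hu, Li and Xu \cite{HLX24} did so for $n=1$ and $-7\leq p<1$, and for $p\geq n$ under the condition
\[
\max f<\gamma_0:=\sup_{r>0}e^{-pr}\sinh^nr .
\]
Li, Wan and Xu \cite{LWX23} solved \eqref{eq-measure} for discrete measures. All these results assume that the data are even, as do those on the Christoffel-Minkowski problem in \cite{HLX24,LuW24}. To our knowledge, existence without evenness had been studied only for $n=1$, $p=-1$ \cite{LW23}, and uniqueness was known only for constant $f$; see \cite[Section 8]{LX22} and \cite{LW24}.

\subsection{Existence and uniqueness results}
Our first theorem removes the evenness assumption from Theorem A.

\begin{thm}\label{thm-smooth}
Let $p\neq-n$, and let $f$ be any smooth positive function on $\Sn$.
\begin{enumerate}
\item For every $v>0$ there is $\gamma>0$ such that \eqref{eq-smooth} has a smooth solution whose body has volume $v$.
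\item If $p<n$, then \eqref{eq-smooth} has a smooth solution with $\gamma=1$.
\end{enumerate}
\end{thm}

The range of $p$ is optimal. At $p=-n$ there is a Kazdan-Warner type obstruction \cite[Section 9]{LX22}, and the next theorem shows that (2) fails for $p\geq n$.

For $p\geq0$ we can treat all measures. Let $V(K)$ be the volume of $K$. The \emph{volume radius} $r(K)$ is the radius of a geodesic ball of the same volume.

\begin{thm}\label{thm-measure}
Let $p\geq0$, and let $\mu$ be a Borel measure on $\Sn$ of total mass $|\mu|\in(0,\infty)$.
\begin{enumerate}
\item If $p>0$, then \eqref{eq-measure} has a solution if and only if $\mu$ is not concentrated at one point. If $p=0$, it has a solution if and only if either
\begin{equation}\label{eq-atom}
\mu(\{z\})<\tfrac12|\mu|\quad\text{for all }z\in\Sn,
\end{equation}
or $\mu$ consists of two atoms of equal mass.
\item In these cases there is exactly one solution $(K_v,\gamma(v))$ with $V(K_v)=v$ for every $v>0$. The one exception is $p=0$ with two equal atoms, where $K_v$ is a lens and is unique up to translation along its axis.
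\item The function $\gamma(v)$ is continuous. With $r=r(K_v)$ and $C=C(n,p,\mu)$,
\begin{equation}\label{eq-gamma}
\frac{\omega_n}{|\mu|}e^{-pr}\sinh^nr\leq\gamma(v)\leq Ce^{-pr}(e^{2r}-1)^{n/2}.
\end{equation}
If $p<n$, then $\gamma$ is an increasing bijection of $(0,\infty)$. Hence $S_p(K,\cdot)=\mu$ has exactly one solution, with the same exception as in (2). If $p\geq n$, then $\gamma$ is bounded.
\end{enumerate}
\end{thm}

Condition \eqref{eq-atom} also appears in the theory of the conformal barycenter \cite{DE86}. Uniqueness fails for every $p\in[-n,0)$, even for smooth positive even $f$; see Remark \ref{rem-nonunique}. The two theorems together give the following.

\begin{cor}
Let $p\geq0$ and $d\mu=f\,d\sigma$, with $f$ smooth and positive. Then every solution of \eqref{eq-measure} is smooth and uniformly h-convex. If $p\geq n$ and the mean value of $f$ is less than $\gamma_0$, then \eqref{eq-smooth} has a smooth solution with $\gamma=1$.
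\end{cor}

Thus the pointwise bound in \cite{HLX24} can be replaced by a bound on the mean. Constant functions show that $\gamma_0$ cannot be increased.

\subsection{A geometric inequality in hyperbolic space}
For h-convex bodies $K,L$ and $s\in[0,1]$, define
\[
(1-s)\cdot K+_0s\cdot L=\{X:\ b_z(X)\leq(1-s)u_K(z)+su_L(z)\ \text{ for all }z\in\Sn\}.
\]
Uniqueness in Theorem \ref{thm-measure} rests on the following inequalities.

\begin{thm}\label{thm-BM}
For all h-convex bodies $K,L\subset\Hn$ and $s\in(0,1)$,
\begin{align}
r\big((1-s)\cdot K+_0s\cdot L\big)&\geq(1-s)r(K)+s\,r(L),\label{eq-BM}\\
\int_{\Sn}(u_L-u_K)\,dS(K,\cdot)&\geq\omega_n\sinh^nr(K)\,\big(r(L)-r(K)\big).\label{eq-Mink}
\end{align}
If $K$ is neither a geodesic ball nor a lens, then equality holds in either inequality only for $L=K$.
\end{thm}

Concentric balls give equality. We call \eqref{eq-BM} logarithmic because it interpolates $\log\g$, in analogy with \cite{BLYZ12}; it needs no symmetry. For $p>0$ the $p$-mean of $\g_K$ and $\g_L$ is at least their geometric mean. So \eqref{eq-BM} proves the $p$-Brunn-Minkowski inequality for the volume conjectured in \cite[Section 10]{LX22} when $V(K)=V(L)$ and the coefficients add up to $1$. Earlier Brunn-Minkowski inequalities in this setting include the horocyclic inequality of Assouline and Klartag in $\mathbb H^2$ \cite{AK22}, and inequalities for weighted functionals obtained by projecting to Euclidean space \cite[Section 12]{LX22}, \cite{BH26}.

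The facets of a polytope are flat, so the Euclidean Brunn-Minkowski inequality applies to them. The idea of bounding the Hessian of the volume by inequalities on the facets goes back to Aleksandrov; see \cite{CKMS19,SvH19} for recent versions. Those proofs use the homogeneity of the volume, which is not available here. We use instead the inner parallel bodies, a classical device (see \cite[Chapter 7]{Sch14}), and show that the Hessian of the volume radius cannot acquire a positive eigenvalue as these bodies grow.

We do not characterize the admissible measures for $p<0$, and we do not treat the Christoffel-Minkowski problem. We also leave open the conjecture of \cite{LX22} for unequal volumes and for the other modified quermassintegrals.

\subsection{Organization of the paper}
Section \ref{sec-bodies} contains basic facts on h-convex bodies. In Section \ref{sec-poly} we compute and estimate the Hessian of the volume of polytopes. Theorem \ref{thm-BM} is proved in Section \ref{sec-BM}, and Theorem \ref{thm-measure} in Section \ref{sec-measure}. Section \ref{sec-smooth} proves Theorem \ref{thm-smooth} and does not depend on Sections \ref{sec-poly}--\ref{sec-measure}.

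\section{Horospherically convex bodies}\label{sec-bodies}

\subsection{Horo-balls and lenses}
We refer to \cite{ACW21,LX22} for background. With $\bar g$ and $\nabla$ the metric and connection of $\Hn$,
\begin{equation}\label{eq-Busemann}
\nabla b_z=X-e^{-b_z}(z,1),\qquad|\nabla b_z|=1,\qquad\nabla^2b_z=\bar g-db_z\otimes db_z .
\end{equation}
Thus $b_z$ is convex and $e^{b_z}$ is strictly convex. The map $z\mapsto\nabla b_z(X)$ is a diffeomorphism onto the unit tangent sphere at $X$. The maximum of $b_z$ on the closed ball $B(X,t)$ is $b_z(X)+t$. We write $\g_X(z)=e^{b_z(X)}$.

In the upper half-space model with $z=\infty$ and $O=(0,1)$, we have $b_z(x,y)=-\log y$. If $z'\neq z$ corresponds to $c\in\R^n$, then $e^{b_{z'}}=\frac{1-z\cdot z'}{2}\cdot\frac{|x-c|^2+y^2}{y}$. So the horo-ball $\{b_{z'}\leq u'\}$ meets the horosphere $\{b_z=u\}$ in the set
\begin{equation}\label{eq-R}
|x-c|\leq e^{-u}R,\qquad\text{where}\quad1+R^2=\frac{2e^{u+u'}}{1-z\cdot z'} .
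\end{equation}
Hence a lens is bounded by two flat $n$-balls of radius $R$. It is determined up to isometry by $R$, and its volume increases strictly from $0$ to $\infty$ with $R$. By \eqref{eq-Busemann}, the angle $\theta$ between the two outer normals along the rim satisfies $\cos\theta=1-2/(1+R^2)$, that is, $R=\cot(\theta/2)$.

Let $\A(K)$ be the area of $\partial K$. It is monotone under inclusion of convex bodies, since the nearest point projection is $1$-Lipschitz. The isoperimetric inequality \cite{Sch48} states that
\begin{equation}\label{eq-iso}
\A(K)\geq\A_0(K):=\omega_n\sinh^nr(K),
\end{equation}
with equality only for geodesic balls. The next lemma is due to Borisenko and Miquel \cite{BM99}.

\begin{lem}\label{lem-inradius}
Let $B(X,\varrho)$ be a largest ball in an h-convex body $K$. Then $\cosh d(X,\cdot)\leq e^\varrho$ on $K$. Consequently,
\begin{gather*}
e^\varrho\g_X\leq\g_K\leq2e^\varrho\g_X,\qquad\cosh r(K)\leq e^\varrho\leq e^{r(K)},\\
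\omega_n\sinh^n\varrho\leq\A(K)\leq\omega_n(e^{2\varrho}-1)^{n/2}.
\end{gather*}
\end{lem}

\begin{proof}
For the first claim we may take $X=O$. The function $\max_z(b_z-u_K(z))$ attains its minimum $-\varrho$ at $O$, and $\nabla b_z(O)=(-z,0)$. So $0$ is a convex combination of points $z_i$ with $u_K(z_i)=\varrho$. Every $Y=(y,y_{n+1})\in K$ satisfies $y_{n+1}-y\cdot z_i\leq e^\varrho$. Averaging gives $\cosh d(O,Y)=y_{n+1}\leq e^\varrho$. The other claims follow by comparing $K$ with the two balls.
\end{proof}

\subsection{Horospherical Wulff shapes}
Let $Z\subset\Sn$ be a closed set with at least two points. The Wulff shape of $h\in C(Z)$ is the compact set
\[
[h]=\{X:\ b_z(X)\leq h(z)\text{ for all }z\in Z\}.
\]
Convergence of bodies always refers to the Hausdorff metric. For polytopes, the variational formula below is in \cite{LWX23}. Our proof uses radial functions, as in \cite{HLYZ16}.

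\begin{lem}\label{lem-Wulff}
Let $K=[h]$ and $B(X_0,\rho)\subset K\subset B(X_0,\rho')$, with $\rho>0$.
\begin{enumerate}
\item If $|\tilde h-h|\leq\delta<\rho$, then the radial functions of $[\tilde h]$ and $K$ about $X_0$ differ by at most $\delta\rho'/\rho$.
\item $S(K,\cdot)$ is concentrated on $\{z\in Z:u_K(z)=h(z)\}$, and $K$ is the intersection of its supporting horo-balls with centers in $\supp S(K,\cdot)$.
\item For $g\in C(Z)$ we have $\frac{d}{ds}\big|_{s=0}V([h+sg])=\int g\,dS(K,\cdot)$.
\item If h-convex bodies $K_j$ converge to $K$, then $V(K_j)\to V(K)$, and $S(K_j,\cdot)\to S(K,\cdot)$ weakly.
\end{enumerate}
\end{lem}

\begin{proof}
Along each ray from $X_0$, the function $\max_Z(b_z-h)$ is convex. It is at most $-\rho$ at $X_0$ and vanishes at distance at most $\rho'$. This gives (1).

Call $X\in\partial K$ regular if $K$ has a unique outer normal $\nu$ there. Almost every boundary point is regular. At such a point, $G(X)$ is the only $z\in Z$ with $b_z(X)=h(z)$, which proves the first part of (2). The intersection in the second part is a convex set containing $K$. Its boundary contains almost all of $\partial K$, so it equals $K$.

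Let $\ell(\xi)$ be the radial function of $K$. Then
\[
V(K)=\int_{\Sn}\int_0^{\ell}\sinh^nt\,dt\,d\xi,\qquad
\int g\,dS(K,\cdot)=\int_{\Sn}g(G)\frac{\sinh^n\ell}{\langle\partial_r,\nu\rangle}\,d\xi ,
\]
and $\langle\partial_r,\nu\rangle\geq\rho/\rho'$ by convexity. At a regular point $X$ the maximizer is unique. Hence $\max_Z(b_z-h-sg)$ is differentiable at $(X,0)$, with gradient $\nu$ and $s$-derivative $-g(G(X))$. So the radial function of $[h+sg]$ has derivative $g(G)/\langle\partial_r,\nu\rangle$ at $s=0$ for almost every $\xi$. Now (1) and dominated convergence give (3).

In (4), the radial functions converge uniformly. The normals converge in every direction which is regular for all the bodies, so dominated convergence applies again.
\end{proof}

\section{Horospherically convex polytopes}\label{sec-poly}

\subsection{Second variations of volume and area}
Fix distinct points $z_1,\dots,z_N\in\Sn$, $N\geq2$, and write $b_i=b_{z_i}$. For $u\in\R^N$ let
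\[
P(u)=\bigcap_i\{b_i\leq u_i\},\quad F_i=P(u)\cap\{b_i=u_i\},\quad a_i=\mathcal H^n(F_i),\quad l_{ij}=\mathcal H^{n-1}(F_i\cap F_j).
\]
We call $F_i$ a \emph{facet} if $a_i>0$. Let $U$ be the open convex set of those $u$ for which $P(u)$ has interior points. Let $U_+\subset U$ be the open subset on which every $F_i$ is a facet. By Lemma \ref{lem-Wulff}, $V(u):=V(P(u))$ is $C^1$ on $U$ and $\partial_iV=a_i$.

Let $R_{ij}=\cot(\theta_{ij}/2)$ be given by \eqref{eq-R} for the pair $i,j$. Then $a_i=e^{nu_i}\mathcal V_i$, where $\mathcal V_i$ is the Lebesgue measure of an intersection of balls in $\R^n$. These balls have fixed distinct centers, and their radii $\rho_{ij}$, $j\neq i$, are given by
\begin{equation}\label{eq-rho}
\rho_{ij}^2=e^{-2u_i}R_{ij}^2=\frac{2e^{u_j-u_i}}{1-z_i\cdot z_j}-e^{-2u_i}.
\end{equation}
In particular $a_i$ is locally Lipschitz on $U$, and $F_i$ has at most one point unless it is a facet.

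If $n\geq2$, spheres with distinct centers meet in an $\mathcal H^{n-1}$-null set, so $l_{ij}$ is continuous on $U$. If $n=1$ and $u\in U_+$, each vertex lies on exactly two of the horocycles, so $l_{ij}$ is locally constant on $U_+$. In both cases $\mathcal V_i$ is a $C^1$ function of the radii near the values coming from $U_+$, with $\partial\mathcal V_i/\partial\rho_{ij}=e^{-(n-1)u_i}l_{ij}$. Hence $V$ is $C^2$ on $U_+$.

Fix $\psi\in\R^N$. A dot denotes the derivative in direction $\psi$, and $a_i'$ denotes the derivative of $a_i$ in direction $\one=(1,\dots,1)$. Let $Q$ be the Hessian of $V$, and define
\begin{gather*}
m(\psi)=\sum_ia_i\psi_i,\qquad\|\psi\|^2=\sum_ia_i\psi_i^2,\qquad T(\psi)=\sum_ia_i'\psi_i^2,\\
E_+(\psi)=\sum_{i<j}\frac{l_{ij}}{2R_{ij}}(\psi_i+\psi_j)^2,\qquad
E_-(\psi)=\sum_{i<j}\frac{l_{ij}R_{ij}}{2}(\psi_i-\psi_j)^2 .
\end{gather*}
We use the same letter for a quadratic form and its bilinear form.

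\begin{lem}\label{lem-Hess}
On $U_+$ we have
\begin{gather}
\dot a_i=n\psi_ia_i+\sum_{j\neq i}l_{ij}\frac{\psi_j-\psi_i\cos\theta_{ij}}{\sin\theta_{ij}},\qquad
a_i'=na_i+\sum_{j\neq i}\frac{l_{ij}}{R_{ij}},\label{eq-adot}\\
Q(\psi)=n\|\psi\|^2+E_+(\psi)-E_-(\psi),\qquad T(\psi)\geq n\|\psi\|^2+E_+(\psi).\label{eq-Q}
\end{gather}
\end{lem}

\begin{proof}
Write $R=R_{ij}$ and $\psi_\pm=\psi_j\pm\psi_i$. Differentiating \eqref{eq-rho} gives
\begin{equation}\label{eq-rhodot}
e^{u_i}\dot\rho_{ij}=\frac{(1+R^2)\psi_-+2\psi_i}{2R}=\frac{\psi_++R^2\psi_-}{2R}=\frac{\psi_j-\psi_i\cos\theta_{ij}}{\sin\theta_{ij}} .
\end{equation}
This proves \eqref{eq-adot}. Then \eqref{eq-Q} follows from $Q(\psi)=\sum\psi_i\dot a_i$ and $\psi_i^2+\psi_j^2\geq\psi_+^2/2$.
\end{proof}

The next lemma is the key computation. The area of a single facet need not be log-concave in $u$, but the errors cancel when we sum over the facets.

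\begin{lem}\label{lem-Riccati}
Suppose that $u+t\one\in U_+$ for $t\in[t_1,t_2]$. Then along this segment
\[
Q(\psi)\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\Theta(\psi)\,dt,\qquad
\Theta(\psi):=\frac{n-1}{n}\sum_i\frac{\dot a_i^2}{a_i}+Q(\psi)-E_+(\psi).
\]
\end{lem}

\begin{proof}
By the Euclidean Brunn-Minkowski inequality, $\mathcal V_i^{1/n}$ is a concave function of the radii. So, in the sense of distributions on $U_+$, its second derivative in direction $\psi$ is at most $\sum_j\ddot\rho_{ij}\,\partial\mathcal V_i^{1/n}/\partial\rho_{ij}$. Since $a_i^{1/n}=e^{u_i}\mathcal V_i^{1/n}$, we get
\begin{equation}\label{eq-addot}
\ddot a_i\leq\frac{n-1}{n}\frac{\dot a_i^2}{a_i}+2\psi_i\dot a_i-n\psi_i^2a_i+\sum_{j\neq i}l_{ij}e^{u_i}\ddot\rho_{ij}.
\end{equation}
By \eqref{eq-rho} and \eqref{eq-rhodot},
\[
e^{u_i}\ddot\rho_{ij}=\frac{(1+R^2)\psi_-^2-4\psi_i^2}{2R}-\frac{(\psi_++R^2\psi_-)^2}{4R^3}.
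\]
Exchanging $i$ and $j$ changes the sign of $\psi_-$, and $2\psi_i^2+2\psi_j^2=\psi_+^2+\psi_-^2$. Hence
\[
e^{u_i}\ddot\rho_{ij}+e^{u_j}\ddot\rho_{ji}=\frac{R\psi_-^2}{2}-\frac{\psi_+^2}{R}-\frac{\psi_+^2}{2R^3}.
\]
We drop the last term and sum \eqref{eq-addot} over $i$. By \eqref{eq-Q},
\[
\ddot\A\leq\frac{n-1}{n}\sum_i\frac{\dot a_i^2}{a_i}+2Q(\psi)-n\|\psi\|^2+E_-(\psi)-2E_+(\psi)=\Theta(\psi).
\]
Since $\A=\partial_\one V$, we have $\ddot\A=\partial_\one Q(\psi)$ as distributions. Both $Q(\psi)$ and $\Theta(\psi)$ are continuous on $U_+$. The lemma follows by mollifying and integrating along the segment.
\end{proof}

\subsection{Two estimates for the Hessian}
By Lemma \ref{lem-Wulff}(2), a polytope $P$ is the intersection of the horo-balls of its facets. We use this family of horo-balls to regard $Q$, $T$ and $E_\pm$ as forms attached to $P$.

\begin{lem}\label{lem-Hardy}
For $\rho>0$ there are $c,C>0$, depending only on $n$ and $\rho$, such that every polytope containing a ball of radius $\rho$ satisfies
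\[
Q(\psi)\leq C\|\psi\|^2-c\,T(\psi).
\]
\end{lem}

\begin{proof}
The forms are invariant under isometries, so we may center the ball at $O$. Let $\lambda=\cosh d(O,\cdot)$, $\nu_i=\nabla b_i$ and $w_i=e^{-u_i}$. By \eqref{eq-Busemann}, $w_i=\lambda-\langle\nabla\lambda,\nu_i\rangle$ on $F_i$. Since $\nabla^2\lambda=\lambda\bar g$, the Laplacian of $\lambda$ on $F_i$ is $nw_i$.

The outer conormal of $F_i$ along $F_i\cap F_j$ is $\eta=(\nu_j-\nu_i\cos\theta_{ij})/\sin\theta_{ij}$, and there
\[
\frac{w_j-w_i\cos\theta_{ij}}{\sin\theta_{ij}}=\frac{\lambda}{R_{ij}}-\langle\nabla\lambda,\eta\rangle .
\]
So \eqref{eq-adot} and the divergence theorem on $F_i$ give $(Qw)_i=\sum_{j\neq i}R_{ij}^{-1}\int_{F_i\cap F_j}\lambda$.

Put $y=\one-w$, so that $1-e^{-\rho}\leq y_i\leq1$. As $\lambda\geq\cosh\rho$ on $\partial P$,
\[
(Qy)_i\leq na_i-(\cosh\rho-1)(a_i'-na_i).
\]
The off-diagonal entries of $Q$ are non-negative, and $2\psi_i\psi_j\leq\psi_i^2y_j/y_i+\psi_j^2y_i/y_j$. Therefore
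\[
Q(\psi)\leq\sum_i\frac{(Qy)_i}{y_i}\psi_i^2\leq\frac{n\|\psi\|^2}{1-e^{-\rho}}-(\cosh\rho-1)\big(T(\psi)-n\|\psi\|^2\big).\qedhere
\]
\end{proof}

The second estimate is used only for the equality case of Theorem \ref{thm-BM}.

\begin{lem}\label{lem-Sobolev}
Let $K$ be an h-convex body such that $S(K,\cdot)$ satisfies \eqref{eq-atom}. Then there are $c,C>0$ such that all polytopes $P$ sufficiently close to $K$ satisfy
\[
Q(\psi)\leq-c\|\psi\|^2+CE_+(\psi).
\]
\end{lem}

\begin{proof}
Let $\kappa_n$ be the volume of the unit ball in $\R^n$, and define $R_0$ by $2\kappa_nR_0^n=\A(P)$. The polytope lies in a lens of area $2\kappa_nR_{ij}^n$, so $R_{ij}\geq R_0$ for all $i\neq j$.

There is $\vartheta_0<1$ such that $S(K,\omega)<\vartheta_0\A(K)/2$ for all closed caps $\omega$ of sufficiently small radius $\delta$. Take a finite Lipschitz partition of unity $\{\chi_k\}$ supported in such caps $\omega^k$. By Lemma \ref{lem-Wulff}(4), $S(P,\omega^k)\leq\vartheta_0\kappa_nR_0^n$ for $P$ close to $K$.

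Fix $k$ and put the center of $\omega^k$ at $\infty$ in the half-space model. Let $\{y=y_0\}$ be the supporting horosphere of $P$ with this center. On the facets with $z_i\in\omega^k$, we have $y_0\leq y\leq(1+C\delta)y_0$, and the outer normal is within $C\delta$ of the downward direction. Here $C$ depends only on $K$. By convexity, the vertical projection onto $\{y=y_0\}$ is injective on the union of these facets. On each facet it distorts lengths by a factor $1+O(\delta)$.

Consider the function $g$ on this flat horosphere which equals $\psi_i^2\chi_k(z_i)$ on the image of $F_i$ and vanishes elsewhere. The Euclidean isoperimetric inequality for $BV$ functions and H\"older's inequality give
\[
n\int g\leq\big(|\supp g|/\kappa_n\big)^{1/n}\int|Dg| .
\]
If $\delta$ is fixed small enough, we obtain for some $\vartheta<1$
\begin{equation}\label{eq-BV}
n\sum_ia_i\psi_i^2\chi_k(z_i)\leq\vartheta R_0\sum_{i<j}l_{ij}\big|\psi_i^2\chi_k(z_i)-\psi_j^2\chi_k(z_j)\big| .
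\end{equation}

By \eqref{eq-R}, $|z_i-z_j|\leq C/R_{ij}$, so $\sum_k|\chi_k(z_i)-\chi_k(z_j)|\leq\min\{2,C/R_{ij}\}$. Also $\min\{\psi_i^2,\psi_j^2\}\leq(\psi_+^2+\psi_-^2)/4$. Summing \eqref{eq-BV} over $k$ gives, for any $\e>0$,
\[
n\|\psi\|^2\leq\vartheta R_0\sum_{i<j}l_{ij}\Big(|\psi_+\psi_-|+\frac{\psi_-^2}{2}+\frac{C\psi_+^2}{R_{ij}}\Big)\leq(\vartheta+\e)E_-(\psi)+C_\e E_+(\psi).
\]
Choose $\e<1-\vartheta$ and insert this lower bound for $E_-$ into \eqref{eq-Q}.
\end{proof}

\section{Horospherical logarithmic Brunn-Minkowski inequality}\label{sec-BM}

Regard $r$ and $\A_0=\omega_n\sinh^nr$ as functions of $V$, and put $\beta=n\coth r/\A_0$. Since $dr/dV=1/\A_0$, the Hessian of $r$ on $U_+$ is $(Q-\beta m^2)/\A_0$. Moreover,
\begin{equation}\label{eq-beta}
\frac{d\beta}{dV}=\frac{n}{\A_0^2}-\frac{n+1}{n}\beta^2,\qquad\beta V\geq\frac{n}{n+1}.
\end{equation}
The inequality holds because $V\cosh r\geq\omega_n\int_0^r\sinh^nt\cosh t\,dt$. For a polytope $P$, define
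\[
\Lambda(P)=\max\big\{Q(\psi)-\beta m(\psi)^2:\ \|\psi\|=1\big\}.
\]
The main step towards Theorem \ref{thm-BM} is the following proposition.

\begin{prop}\label{prop-Lambda}
\begin{enumerate}
\item Every polytope satisfies $\Lambda(P)\leq0$.
\item Let $K$ be an h-convex body which is not a ball, and let $S(K,\cdot)$ satisfy \eqref{eq-atom}. Then there is $\e>0$ such that $\Lambda(P)\leq-\e$ for all polytopes $P$ sufficiently close to $K$.
\end{enumerate}
\end{prop}

\subsection{A monotone quantity along inner parallel bodies}
Let $P=P(u)$ with $u\in U_+$. For $t\leq0$, the set $P_t=P(u+t\one)=[u_P+t]$ is the inner parallel body of $P$ at distance $|t|$. It has interior points for $t$ in an interval $(t_*,0]$. By strict convexity, $P_{t_*}$ is a single point $X_*$. Write $\Lambda(t)=\Lambda(P_t)$.

Move a relative interior point of $F_i$ a distance $h$ along the outer normal geodesic. Then $b_i$ increases by $h$, and every other $b_j$ increases by at most $h$. So facets persist as $t$ increases. Thus $(t_*,0]$ splits into finitely many intervals $(t_k,t_{k+1}]$ on which the set of facets is constant. On each of them $\Lambda$ is continuous.

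\begin{lem}\label{lem-derivative}
Let $\psi$ be a maximizer in the definition of $\Lambda=\Lambda(t)$, and let $m=m(\psi)$ and $\bar\psi=m/\A$. Then the upper left Dini derivative of $\Lambda$ at $t$ satisfies
\begin{equation}\label{eq-Dini}
D^-\Lambda\leq-n\frac{\A^2-\A_0^2}{\A\A_0^2}m^2-E_+(\psi-\bar\psi\one)-\Lambda\Gamma,
\end{equation}
where
\[
\Gamma=\Big(\frac{2\beta}{n}+\frac1\A\Big)m^2+T(\psi)-1-\frac{n-1}{n}\Lambda\geq0 .
\]
\end{lem}

\begin{proof}
The maximizer satisfies $\dot a_i=a_i(\beta m+\Lambda\psi_i)$. Hence
\begin{gather*}
Q(\psi)=\beta m^2+\Lambda,\qquad Q(\one,\psi)=m(\beta\A+\Lambda),\\
\sum_i\frac{\dot a_i^2}{a_i}=\beta^2\A m^2+2\beta\Lambda m^2+\Lambda^2 .
\end{gather*}
By \eqref{eq-Q}, $E_+(\one,\psi)=m(\beta\A+\Lambda-n)$. The definition of $\Lambda$ gives $E_+(\one)=Q(\one)-n\A\leq\A(\beta\A+\Lambda-n)$. Therefore
\begin{align*}
E_+(\psi)&=E_+(\psi-\bar\psi\one)+2\bar\psi E_+(\one,\psi)-\bar\psi^2E_+(\one)\\
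&\geq E_+(\psi-\bar\psi\one)+\frac{m^2}{\A}(\beta\A+\Lambda-n).
\end{align*}

We use the fixed vector $\psi$ as a test vector at earlier times. The $t$-derivatives of $V$, $m$ and $\|\psi\|^2$ are $\A$, $Q(\one,\psi)$ and $T(\psi)$. So Lemma \ref{lem-Riccati} yields
\begin{align*}
D^-\Lambda&\leq\Theta(\psi)-\frac{d\beta}{dV}\A m^2-2\beta m\,Q(\one,\psi)-\Lambda T(\psi)\\
&\leq m^2\Big(\frac n\A-\frac{n+1}{n}\beta^2\A-\frac{d\beta}{dV}\A\Big)-E_+(\psi-\bar\psi\one)-\Lambda\Gamma .
\end{align*}
By \eqref{eq-beta}, this is \eqref{eq-Dini}. Finally, \eqref{eq-Q} gives both $T(\psi)\geq n$ and $T(\psi)\geq Q(\psi)\geq\Lambda$. Thus $T(\psi)\geq1+\frac{n-1}{n}\Lambda$, and $\Gamma\geq0$.
\end{proof}

Next we show that $\Lambda$ does not jump upwards when new facets appear.

\begin{lem}\label{lem-birth}
For $t_0\in(t_*,0)$ we have $\limsup_{t\downarrow t_0}\Lambda(t)\leq\Lambda(t_0)$.
\end{lem}

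\begin{proof}
Let $I$ index the facets at time $t_0$, and let $J$ index the additional facets present just after $t_0$. Take a sequence $t\downarrow t_0$ realizing the upper limit, with maximizers $\psi=\psi_I+\psi_J$. Testing with $\one$ shows $Q(\psi)\geq\Lambda(t)\geq-\beta\A$. So $T(\psi)$ is bounded by Lemma \ref{lem-Hardy}.

The finitely many $R_{ij}$ stay between positive constants. For $j\in J$, the diameter of $F_j$ tends to zero, and $na_j\leq\operatorname{diam}(F_j)\sum_il_{ij}$. Hence $a_j/a_j'\to0$, which gives $\|\psi_J\|\to0$ and $m(\psi_J)\to0$. Along a subsequence, $\psi_I$ converges to a vector $\psi^0$ of unit norm for $P_{t_0}$. It remains to prove
\begin{equation}\label{eq-usc}
\limsup Q_t(\psi)\leq Q_{t_0}(\psi^0).
\end{equation}

\textbf{Case 1.} $n\geq2$. The $l_{ij}$ are continuous, and $l_{ij}\to0$ for $j\in J$. So $Q_t(\psi_I)\to Q_{t_0}(\psi^0)$. Lemma \ref{lem-Hardy} gives $Q_t(\psi_J)\leq C\|\psi_J\|^2\to0$. For the mixed term,
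\[
|Q_t(\psi_I,\psi_J)|\leq C\sum_{i\in I,\,j\in J}l_{ij}|\psi_j|\leq C\Big(\sum_{i\in I,\,j\in J}l_{ij}\Big)^{1/2}T(\psi)^{1/2}\to0 .
\]
This proves \eqref{eq-usc}.

\textbf{Case 2.} $n=1$. Each facet has two vertices, so $a_j'\geq c>0$, and we may assume that $\psi_J$ converges too. By \eqref{eq-adot},
\[
Q(\psi)=\|\psi\|^2+\sum_{\text{vertices}}q_{\theta_{ij}}(\psi_i,\psi_j),\qquad q_\theta(x,y)=\frac{2xy-(x^2+y^2)\cos\theta}{\sin\theta}.
\]
The new facets collapse into vertices of $P_{t_0}$. The exterior angles at the vertices which merge add up, in the limit, to the exterior angle at the limiting vertex, which is less than $\pi$. Maximizing over $y$ shows that
\[
q_\theta(x,y)+q_{\theta'}(y,w)\leq q_{\theta+\theta'}(x,w)\qquad\text{for }\theta,\theta'>0,\ \theta+\theta'<\pi .
\]
Repeated use of this inequality at each vertex gives \eqref{eq-usc}.
\end{proof}

\begin{lem}\label{lem-start}
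We have $\limsup_{t\downarrow t_*}\Lambda(t)\leq0$.
\end{lem}

\begin{proof}
Let $\Phi:\R^{n+1}\to\Hn$ be the radial volume preserving diffeomorphism centered at $X_*$. It is smooth, and $\Phi(x)=\exp_{X_*}(x+O(|x|^3))$. Fix $\e\in(0,1)$. By \eqref{eq-Busemann}, the Hessian of $e^{\e b_i}\circ\Phi$ at $0$ is a positive multiple of $I-(1-\e)db_i\otimes db_i$, which is positive definite. So these functions are convex on a ball $\mathcal B$ about $0$.

For $t$ close to $t_*$, the polytope $P_t$ and its small perturbations lie in $\Phi(\mathcal B)$. By the Euclidean Brunn-Minkowski inequality, $V^{1/(n+1)}$ is then locally concave in the variables $e^{\e u_i}$. Along a straight line in these variables, with $\dot u=\psi$, we have $\ddot u_i=-\e\psi_i^2$. Using \eqref{eq-beta}, we get
\[
Q(\psi)-\e\|\psi\|^2\leq\frac{n}{n+1}\frac{m(\psi)^2}{V}\leq\beta m(\psi)^2 .
\]
Thus $\Lambda(t)\leq\e$ for $t$ close to $t_*$.
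\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-Lambda}]
By \eqref{eq-Dini} and \eqref{eq-iso}, $D^-\Lambda\leq0$ wherever $\Lambda\geq0$. So $\max\{\Lambda,0\}$ is non-increasing on each $(t_k,t_{k+1}]$. By Lemma \ref{lem-birth} it is non-increasing on all of $(t_*,0]$. Lemma \ref{lem-start} now gives (1).

For (2), choose a neighborhood of $K$ on which $\A-\A_0$ is bounded away from zero and Lemmas \ref{lem-Hardy} and \ref{lem-Sobolev} hold with fixed constants. By Lemma \ref{lem-Wulff}(1), there is $\tau>0$ such that $P_t$ lies in this neighborhood whenever $t\in[-\tau,0]$ and $P$ is close enough to $K$. The constants below depend only on the neighborhood.

Suppose that $t\in[-\tau,0]$ and $-\e_1\leq\Lambda(t)\leq0$, with $\e_1$ small. Then $Q(\psi)\geq-\e_1$ for a maximizer $\psi$. So the two lemmas give $T(\psi)\leq C$ and $E_+(\psi)\geq c$. On the other hand, $E_+(\one)\leq\beta\A^2$ by (1), and hence
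\[
E_+(\psi)\leq2E_+(\psi-\bar\psi\one)+2\beta m^2 .
\]
Thus \eqref{eq-Dini} gives $D^-\Lambda\leq-2c_1+C\e_1\leq-c_1$ for some $c_1>0$, once $\e_1$ is fixed small enough.

By Lemma \ref{lem-birth}, $\max\{\Lambda,-\e_1\}$ is therefore non-increasing on $[-\tau,0]$. If $\Lambda(0)>-\e_1$, then $\Lambda$ decreases at rate at least $c_1$ on the whole interval. We conclude that $\Lambda(P)\leq-\min\{\e_1,c_1\tau\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-BM}}

\begin{proof}[Proof of the inequalities]
Fix $z_1,\dots,z_N$. The function $r(P(u))$ is locally $C^{1,1}$ on $U$. The set $F_i$ can be a single point only if $u_i$ is the maximum or the minimum of $b_i$ on the intersection of the other horo-balls. So for almost every $u\in U$, each $F_i$ is either a facet or empty. Near such $u$ the horo-balls with $F_i=\emptyset$ play no role, and therefore
\begin{equation}\label{eq-ae}
\partial_\psi^2\,r(P(u))\leq\Lambda(P(u))\,\|\psi\|^2/\A_0\leq0\qquad\text{for almost every }u\in U.
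\end{equation}
Hence $r(P(u))$ is concave on $U$.

Let $\psi=u_L-u_K$ and $\chi(s)=r([u_K+s\psi])$. Choose finite sets $Z_1\subset Z_2\subset\cdots$ with dense union in $\Sn$. The polytopes $P_k(s)=[(u_K+s\psi)|_{Z_k}]$ decrease to $[u_K+s\psi]$. So $\chi$ is the limit of the concave functions $\chi_k(s)=r(P_k(s))$, and is concave on $[0,1]$. This is \eqref{eq-BM}. By Lemma \ref{lem-Wulff}(3), the inequality $\chi'(0)\geq\chi(1)-\chi(0)$ is \eqref{eq-Mink}.
\end{proof}

\begin{lem}\label{lem-atom}
If $S(K,\{z_0\})\geq\A(K)/2$ for some $z_0\in\Sn$, then $K$ is a lens.
\end{lem}

\begin{proof}
Write $2S(K,\cdot)/\A(K)=\delta_{z_0}+\mu'$, where $\mu'$ is a probability measure. Let $R_*$ be the parameter in \eqref{eq-R} of a lens of volume $V(K)$. Put $\g_*^2=1+R_*^2$ and $\Psi(z)=\g_*^2(1-z\cdot z_0)$. For $z\neq z_0$, the body $K$ lies in the lens formed by its supporting horo-balls at $z_0$ and $z$. So \eqref{eq-R} gives
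\begin{equation}\label{eq-lens}
2\g_K(z_0)\g_K(z)\geq\Psi(z)\qquad\text{for all }z\in\Sn,
\end{equation}
and equality at one point forces $K$ to be a lens.

Let $L_t$ be the lens of volume $V(K)$ defined by
\[
x_{n+1}-x\cdot z_0\leq\g_*e^{-t},\qquad x_{n+1}+x\cdot z_0\leq\g_*e^{t}.
\]
Multiplying the two inequalities shows that the part of $x$ orthogonal to $z_0$ has length at most $R_*$. Hence
\[
\g_{L_t}(z)\leq\frac{1+z\cdot z_0}{2}\g_*e^{-t}+\frac{1-z\cdot z_0}{2}\g_*e^t+R_* .
\]
Since $\g_{L_t}(z_0)=\g_*e^{-t}$, we get $2\g_{L_t}(z_0)\g_{L_t}\leq\Psi+Ce^{-t}$ for $t\geq0$. Now \eqref{eq-Mink} yields
\[
\int\log\big(2\g_K(z_0)\g_K\big)\,d\mu'\leq\int\log(\Psi+Ce^{-t})\,d\mu' .
\]
Letting $t\to\infty$, we see that \eqref{eq-lens} is an equality $\mu'$-almost everywhere.
\end{proof}

\begin{proof}[Proof of the equality case]
Equality in \eqref{eq-BM} or \eqref{eq-Mink} means that $\chi$ is affine. Let $K$ be neither a ball nor a lens. By Lemma \ref{lem-atom}, Proposition \ref{prop-Lambda}(2) applies to $K$.

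Suppose that $\int\psi^2dS(K,\cdot)>0$. By Lemma \ref{lem-Wulff}(1), the polytopes $P_k(s)$ and their small perturbations are uniformly close to $K$ for large $k$ and $0\leq s\leq s_0$, with $s_0$ small. Then \eqref{eq-ae} and Lemma \ref{lem-Wulff}(4) give $\chi_k''\leq-c<0$ on $(0,s_0)$ in the sense of distributions, with $c$ independent of $k$. This passes to the limit and contradicts the fact that $\chi$ is affine.

So $u_L=u_K$ on $\supp S(K,\cdot)$, and $L\subset K$ by Lemma \ref{lem-Wulff}(2). Also $r(L)-r(K)=\chi'(0)=0$. Hence $L=K$, which completes the proof of Theorem \ref{thm-BM}.
\end{proof}

\section{Existence and uniqueness of solutions for Borel measures}\label{sec-measure}

\subsection{The variational problem}
For $h\in C(\Sn)$ let
\[
J(h)=\frac1p\int e^{ph}d\mu\quad(p\neq0),\qquad J(h)=\int h\,d\mu\quad(p=0).
\]
This functional is increasing in $h$. It was used for even data in \cite{LX22}.

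\begin{prop}\label{prop-exist}
Let $\mu\neq0$ satisfy one of the following conditions:
\begin{enumerate}
\item $p>0$ and $\mu$ is not concentrated at one point;
\item $p=0$ and \eqref{eq-atom} holds;
\item $-n<p<0$ and $d\mu=f\,d\sigma$ with $f\in L^{n/(n+p)}(\Sn)$.
\end{enumerate}
Then $J(u_K)$ attains its minimum among the h-convex bodies of any given volume $v$, and every minimizer solves \eqref{eq-measure}.
\end{prop}

\begin{proof}
Write $X=(\xi\sinh d,\cosh d)$ with $\xi\in\Sn$. Then $\g_X(z)\geq\max\{e^{-d},(1-\xi\cdot z)\sinh d\}$. We first examine $J(\log\g_X)$ as $d\to\infty$.

In case (1) it tends to $\infty$, because $\min_\xi\int(1-\xi\cdot z)^pd\mu>0$. In case (2) there are $\delta>0$ and $\vartheta<1/2$ with $\mu(\{1-\xi\cdot z<\delta\})\leq\vartheta|\mu|$ for all $\xi$. For large $d$ this gives
\[
J(\log\g_X)\geq|\mu|\big((1-\vartheta)\log(\delta\sinh d)-\vartheta d\big)\to\infty .
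\]
In case (3) we have $\int\g_X^{-n}d\sigma=\omega_n$, and $\g_X^p\to0$ in measure. So $\g_X^p\to0$ weakly in $L^{n/|p|}$. Thus $J(\log\g_X)\to0$, while the infimum of $J(u_K)$ is negative.

Since $J(u_K)\geq J(\log\g_X)$ for all $X\in K$, a minimizing sequence $K_j$ is bounded in all three cases. Its inradii are bounded below by Lemma \ref{lem-inradius}. The functions $u_{K_j}$ are uniformly Lipschitz, so a subsequence converges to some $h$. By Lemma \ref{lem-Wulff}, $K_j\to K=[h]$, and $K$ is a minimizer.

Let $g\in C(\Sn)$. By Lemma \ref{lem-Wulff} and the implicit function theorem, there is a $C^1$ function $t(s)$ with $t(0)=0$ such that $h_s=u_K+sg+t(s)$ satisfies $V([h_s])=v$. Moreover $t'(0)=-\int g\,dS(K,\cdot)/\A(K)$. Since $J(h_s)\geq J(u_{[h_s]})\geq J(u_K)$, we obtain $\int(g+t'(0))\g_K^p\,d\mu=0$. This is \eqref{eq-measure} with
\begin{equation}\label{eq-gammaformula}
\gamma=\A(K)\Big/\int\g_K^p\,d\mu .\qedhere
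\end{equation}
\end{proof}

\subsection{Proof of Theorem \ref{thm-measure}}

\begin{proof}[Proof of (1)]
By Lemma \ref{lem-Wulff}(2), the support of $S(K,\cdot)$ has at least two points. By Lemma \ref{lem-atom}, $S(K,\cdot)$ satisfies \eqref{eq-atom} unless $K$ is a lens. The measure of a lens consists of two equal atoms. So the conditions are necessary. Proposition \ref{prop-exist} and the lenses show that they are sufficient, for every prescribed volume.
\end{proof}

\begin{proof}[Proof of (2)]
Let $K$ solve \eqref{eq-measure}, let $V(L)=V(K)$, and put $\psi=u_L-u_K$. By \eqref{eq-Mink},
\begin{equation}\label{eq-min}
\gamma\big(J(u_L)-J(u_K)\big)=\int\frac{e^{p\psi}-1}{p}\,dS(K,\cdot)\geq\int\psi\,dS(K,\cdot)\geq0,
\end{equation}
where the quotient means $\psi$ if $p=0$. So every solution is a minimizer. If $L$ is also a solution, then equality holds throughout \eqref{eq-min}.

For $p>0$ this forces $\psi=0$ on $\supp S(K,\cdot)$. Then $L\subset K$, and so $L=K$.

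Let $p=0$ and assume \eqref{eq-atom}, so that neither body is a lens. By Theorem \ref{thm-BM}, $K=L$ unless both are balls. The measure of $B(X,r)$ has density $\g_X^{-n}\sinh^nr$, whose multiples determine $X$. So $K=L$ in this case too.

If $\mu$ consists of two atoms, then Lemma \ref{lem-Wulff}(2) shows that every solution is a lens with these two centers. By \eqref{eq-R}, two such lenses of equal volume differ by a translation along the axis.
\end{proof}

\begin{proof}[Proof of (3)]
In the exceptional case we choose lenses $K_v$ with a common midpoint. Otherwise, the proof of Proposition \ref{prop-exist} shows that the minimizers $K_v$ lie in a compact family of h-convex bodies when $v$ ranges over a compact subset of $(0,\infty)$. Limits of solutions are solutions, by Lemma \ref{lem-Wulff}(4). So uniqueness implies that $K_v$ is continuous in $v$, and hence so are $\gamma(v)$ and $I(v):=J(u_{K_v})$.

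Comparison with the ball $B(O,r)$ gives $\int\g_{K_v}^pd\mu\leq e^{pr}|\mu|$. Lemma \ref{lem-inradius} gives
\[
\int\g_{K_v}^pd\mu\geq2^{-p}e^{pr}\min_X\int\g_X^pd\mu,
\]
and the minimum is positive. Now \eqref{eq-gamma} follows from \eqref{eq-gammaformula}, \eqref{eq-iso} and the upper bound for $\A$ in Lemma \ref{lem-inradius}.

It remains to show that $\gamma$ is strictly increasing for $p<n$. Fix $v_0$, and let $K=K_{v_0}$ and $\A=\A(K)$. The function $e^{-nt}\A([u_K+t])$ is non-decreasing. For a finite family of horo-balls this follows from \eqref{eq-adot}, and in general it follows by approximation. Integrating, we get
\[
V([u_K+t])\geq v_0+\frac{\A}{n}(e^{nt}-1)
\]
for all small $t$ of either sign. Using these bodies as competitors, we find for $v$ near $v_0$
\[
I(v)\leq\phi(v):=J\Big(u_K+\frac1n\log\Big(1+\frac{n(v-v_0)}{\A}\Big)\Big),
\]
with equality at $v_0$. Here $\phi'(v_0)=1/\gamma(v_0)$, and $\phi''<0$ because $0\leq p<n$.

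So the difference of $I$ and an affine function never has a local minimum. Hence $I$ is strictly concave, and $1/\gamma(v)$ is a supergradient of $I$ at $v$. Thus $\gamma$ is strictly increasing, and by \eqref{eq-gamma} it is onto $(0,\infty)$. This completes the proof of Theorem \ref{thm-measure}.
\end{proof}

\begin{rem}\label{rem-nonunique}
Uniqueness fails for $-n\leq p<0$. For $p=-n$ and $f\equiv1$, all balls are solutions.

Let $-n<p<0$, and fix $v$ and $z_0$. Choose a ball $L$ of volume $v$ so far out towards $z_0$ that $\g_L^p(z_0)>2$. Let $f$ be smooth, positive and even, with $\int f\,d\sigma=1$, and so concentrated near $\pm z_0$ that $\int\g_L^pf\,d\sigma>1$. An origin symmetric body has $\g\geq1$, and hence $\int\g^pf\,d\sigma\leq1$. So the minimizer in Proposition \ref{prop-exist} is not origin symmetric. Its reflection in $O$ is a second solution of \eqref{eq-measure} with the same $v$ and $\gamma$.
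\end{rem}

\section{Existence of smooth solutions for all $p\neq-n$}\label{sec-smooth}

In this section we prove Theorem \ref{thm-smooth}. As in \cite{Che23,HLX24}, we use a degree argument. Two further ingredients are needed without evenness: a bound on the position of the body, and a deformation which isolates one ball among the isotropic solutions at $p=-n$. We use the following facts, where $u=\log\g$.

\begin{thmB}[{\cite[Sections 2, 3, 8 and 9.2]{LX22}}]
A smooth positive function $\g$ satisfies $A[\g]>0$ if and only if $\g=\g_K$ for a smooth uniformly h-convex body $K$. In that case $dS(K,\cdot)=\det A[\g]\,d\sigma$, and the following hold.
\begin{enumerate}
\item $\lambda:=\cosh d(O,G^{-1}(z))$ equals $\frac\g2(|Du|^2+1+\g^{-2})$, and $D\lambda=A[\g]Du$.
\item $\int_{\Sn}(Du+z)\,dS(K,\cdot)=0$.
\item If $\g^n\det A[\g]$ is constant, then $K$ is a geodesic ball.
\end{enumerate}
\end{thmB}

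Every solution of \eqref{eq-smooth} satisfies
\begin{equation}\label{eq-KW}
\int_{\Sn}\g^p\big(Df-(n+p)fz\big)\,d\sigma=0 .
\end{equation}
Indeed, $\int D(f\g^p)\,d\sigma=n\int f\g^pz\,d\sigma$ by the divergence theorem, and Theorem B(2) gives $\int f\g^pDu\,d\sigma=-\int f\g^pz\,d\sigma$.

\subsection{The deformation}
Fix $p\neq-n$ and $f$. For $t\in[1,2]$ let $p_t=p$ and $f_t=f^{t-1}$. For $t\in[0,1]$ let
\begin{gather*}
p_t=-n+t(n+p),\qquad\tau_t=-\frac{1-t}{2}\operatorname{sgn}(n+p),\\
f_t=e^{\tau_t\zeta\cdot z},\qquad\zeta=\frac{\int z\,\g^{p_t}d\sigma}{\int\g^{p_t}d\sigma}.
\end{gather*}
Note that $f_t$ depends on the unknown when $t<1$. Fix $\alpha\in(0,1)$. On the open set $\{(u,c)\in C^{2,\alpha}(\Sn)\times\R:A[e^u]>0\}$ define
\[
\mathcal F_t(u,c)=\big(\log\det A[e^u]-p_tu-\log f_t-c,\ \mathcal N(u,c)\big)\in C^\alpha(\Sn)\times\R .
\]
For part (1) of Theorem \ref{thm-smooth} we take $\mathcal N=V([u])-v$, and for part (2) we take $\mathcal N=c$.

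The differential of $V([u])$ is integration against $\det A[e^u]$. So $\mathcal F$ is smooth in $(t,u,c)$ on each of the two $t$-intervals. Its linearization is a second order elliptic operator up to terms of finite rank, so $\mathcal F_t$ is Fredholm of index $0$. By elliptic regularity, the zeros of $\mathcal F_t$ are smooth solutions of \eqref{eq-smooth} with data $p_t,f_t$ and $\gamma=e^c$.

\begin{lem}\label{lem-zeta}
For $t\in[0,1]$, every zero of $\mathcal F_t$ has $\zeta=0$, and hence $f_t\equiv1$. The map $\mathcal F_0$ has exactly one zero, and its linearization there is invertible.
\end{lem}

\begin{proof}
Let $\zeta^\top=\zeta-(\zeta\cdot z)z$. The inner product of \eqref{eq-KW} with $\zeta$ reads
\[
\tau_t\int\g^{p_t}f_t|\zeta^\top|^2d\sigma=(n+p_t)\int\g^{p_t}f_t\,\zeta\cdot z\,d\sigma .
\]
Since $|\zeta|\leq1$ and $|\tau_t|\leq\frac12$, we have $|f_t-1|\leq\frac{\sqrt e}{2}|\zeta|$. So the integral on the right is at least $(1-\frac{\sqrt e}{2})|\zeta|^2\int\g^{p_t}d\sigma$. If $\zeta\neq0$, both integrals are positive. This is impossible, because $\tau_t(n+p_t)\leq0$ and the two factors do not vanish together.

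At $t=0$, Theorem B(3) shows that the body is a ball $B(X,r)$. The condition $\zeta=0$ means $\int z\,\g_X^{-n}d\sigma=0$, so $X=O$. Then $e^c=e^{nr}\sinh^nr$, and either choice of $\mathcal N$ determines $r$ and $c$.

The first component of the linearization at this zero is
\[
(\psi,\dot c)\mapsto\frac{e^r}{\sinh r}(\Delta\psi+n\psi)+\frac{n\tau_0}{\omega_n}\,z\cdot\int_{\Sn}\psi(y)\,y\,d\sigma(y)-\dot c .
\]
Expanding in spherical harmonics, and using $\tau_0\neq0$ for those of degree one, we see that it vanishes only if $\psi$ is constant and $\dot c=ne^r\psi/\sinh r$. The linearization of $\mathcal N$ then forces $\psi=\dot c=0$.
\end{proof}

\subsection{A priori estimates}

\begin{lem}[$C^0$ and $C^1$ estimates]\label{lem-C0}
The zeros of $\mathcal F_t$, $t\in[0,2]$, satisfy $\|u\|_{C^1}+|c|\leq C$.
\end{lem}

\begin{proof}
Let $K$ be the body, and let $B(X,\varrho)$ be a largest ball in it. We first bound $d(O,X)$. Suppose that along a sequence of zeros $X$ tends to a point $\xi\in\Sn$ at infinity.

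We use the following observation. If $q$ stays in a bounded subset of $[n/2,\infty)$, then the probability measures proportional to $\g_X^{-q}d\sigma$ converge to $\delta_\xi$. Indeed, $\g_X/\cosh d(O,X)$ converges uniformly to $1-\xi\cdot z$, and $(1-\xi\cdot z)^{-q}$ is bounded away from $\xi$ but not integrable near $\xi$. The same conclusion holds after multiplying the densities by functions lying between two positive constants. Passing to a subsequence, we have one of two cases.

\textbf{Case 1.} $p_t\leq-n/2$. By Lemma \ref{lem-inradius}, the normalized measures $\g^{p_t}d\sigma$ converge to $\delta_\xi$. If $t\leq1$ along a subsequence, this contradicts $\zeta=0$. Otherwise we may assume $t\to t_0\in[1,2]$, and \eqref{eq-KW} gives
\[
Df_{t_0}(\xi)=(n+p)f_{t_0}(\xi)\,\xi .
\]
The left side is orthogonal to $\xi$, and the right side is a non-zero multiple of $\xi$. This is a contradiction.

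\textbf{Case 2.} $p_t\geq-n/2$. Apply an isometry which takes $X$ to $O$. Let $\tilde K$ and $Y$ be the images of $K$ and $O$; we may assume that $Y$ tends to a point $\tilde\xi$ at infinity. The induced map $z\mapsto\tilde z$ of $\Sn$ pushes $S(K,\cdot)$ to $S(\tilde K,\cdot)$, and satisfies
\[
\g_Y(\tilde z)=1/\g_X(z),\qquad d\sigma(\tilde z)=\g_X^{-n}(z)\,d\sigma(z).
\]
By the equation and Lemma \ref{lem-inradius}, $S(K,\cdot)$ is comparable to a multiple of $\g_X^{p_t}d\sigma$. So $S(\tilde K,\cdot)$ is comparable to a multiple of $\g_Y^{-n-p_t}d\sigma$, and after normalization it converges to $\delta_{\tilde\xi}$.

For $\tilde K$, Lemma \ref{lem-inradius} gives $\lambda\leq e^\varrho\leq\g_{\tilde K}$. So $|Du_{\tilde K}|\leq1$ by Theorem B(1), and hence $|Du_{\tilde K}(z)\cdot\tilde\xi|\leq|z-\tilde\xi|$. Therefore the mean of $(Du_{\tilde K}+z)\cdot\tilde\xi$ with respect to $S(\tilde K,\cdot)$ tends to $1$. This contradicts Theorem B(2).

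Thus $d(O,X)\leq C$, and $\g$ is comparable to $e^\varrho$. Integrating the equation shows that $\A(K)$ is comparable to $e^{c+p_t\varrho}$.

If $V(K)=v$, Lemma \ref{lem-inradius} bounds $\varrho$ and $\A(K)$ between positive constants, so $c$ is bounded. If $c=0$, then $\omega_n\sinh^n\varrho\leq Ce^{p_t\varrho}$ with $p_t\leq\max\{p,-n\}<n$, so $\varrho\leq C$. In both cases $u$ and $\lambda$ are bounded, and Theorem B(1) bounds $Du$.
\end{proof}

The $C^2$ estimate is a standard maximum principle computation; compare \cite{Che23,HLX24}. We include it to show that no symmetry is used.

\begin{lem}[$C^2$ estimate]\label{lem-C2}
The zeros of $\mathcal F_t$, $t\in[0,2]$, satisfy $C^{-1}I\leq A[\g]\leq CI$.
\end{lem}

\begin{proof}
Write $A=A[\g]$, $(A^{ij})=A^{-1}$ and $H=\tr A$. By Lemma \ref{lem-C0}, $\det A$ lies between two positive constants. So $H$ and $\tr A^{-1}$ have positive lower bounds, and it suffices to bound $H$ from above.

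The tensor $A+\lambda I=D^2\g+\g I$ is a Codazzi tensor on $\Sn$. Hence
\begin{gather*}
A_{ik,j}=A_{ij,k}+\lambda_k\delta_{ij}-\lambda_j\delta_{ik},\\
\Delta A_{ij}=H_{ij}+n\lambda_{ij}-\Delta\lambda\,\delta_{ij}+nA_{ij}-H\delta_{ij}.
\end{gather*}
Since $\lambda_i=A_{ik}u_k$ and $u_{ij}=A_{ij}/\g+O(1)$, we have
\[
\lambda_{ij}=A_{ij,k}u_k+(A^2)_{ij}/\g+O(H).
\]
The equation gives $A^{ij}A_{ij,k}=O(1)$, so $A^{ij}\lambda_{ij}\leq CH\tr A^{-1}$. At a maximum point of $H$ we also have $\Delta\lambda\geq|A|^2/\g-CH$. At that point, the equation and the concavity of $\log\det$ give
\[
-CH\leq\Delta\log\det A\leq A^{ij}\Delta A_{ij}\leq\Big(CH-\frac{|A|^2}{\g}\Big)\tr A^{-1}.
\]
Since $|A|^2\geq H^2/n$, it follows that $H\leq C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-smooth}}
By Lemmas \ref{lem-C0} and \ref{lem-C2}, the equation is uniformly elliptic and concave along its solutions. The Evans-Krylov and Schauder estimates \cite{GT01} then show that $\{(t,u,c):\mathcal F_t(u,c)=0\}$ is a compact subset of the domain of $\mathcal F$.

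Fredholm maps are locally proper, so $\mathcal F$ is proper on the closure of a neighborhood of this set. Smale's degree modulo $2$ of $\mathcal F_t$ at $0$ is therefore defined and independent of $t$ \cite{Sma65}. By Lemma \ref{lem-zeta}, it equals $1$ at $t=0$. Hence $\mathcal F_2$ has a zero, which is the required solution. This completes the proof of Theorem \ref{thm-smooth}. \qed

\end{document}
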